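\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MI}{\mathcal{I}}
\newcommand{\CN}{\mathcal{CN}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}
\title{Sum-Rate Capacities of Vector Gaussian Interference Channels Beyond the Genie-Aided Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Treating interference as noise is shown to achieve the sum-rate capacity of a vector Gaussian interference channel whenever two explicit matrices are positive semi-definite. This condition contains the genie-aided noisy-interference conditions, and it is strictly weaker even for scalar channels. There it moves the low-power threshold on the cross gains from $\sqrt a+\sqrt b<1$ to $a+b<1$, which is optimal, and at all powers it matches a necessary condition up to a factor $e$. Time division is also shown to achieve the scalar sum-rate capacity on a curve of moderate cross gains, at every power.
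\end{abstract}

\section{Introduction}

In an interference channel (IC), two transmitter--receiver pairs share a medium and each receiver wants only its own message. The capacity region of the scalar Gaussian IC is known when the interference is strong \cite{Carleial,HK,Sato}, and is known to within one bit in general \cite{ETW}.

In standard form, the scalar channel is
\begin{equation}\label{eq:scalar}
y_1=x_1+\sqrt a\,x_2+z_1,\qquad y_2=\sqrt b\,x_1+x_2+z_2,
\end{equation}
with unit-variance noises and average powers $P_1,P_2>0$. An IC has \emph{noisy interference} if Gaussian inputs and treating interference as noise (TIN) achieve its sum-rate capacity. By supplying the receivers with side information from a genie, the authors of \cite{SKC,MK,AV} proved that this is the case when
\begin{equation}\label{eq:classical}
\sqrt a\,(1+bP_1)+\sqrt b\,(1+aP_2)\le1.
\end{equation}
For $a=b$ and low power, (\ref{eq:classical}) stops at $a=1/4$, whereas TIN outperforms time division up to $a=1/2$ \cite{Costa,BHBE}. Later work has produced sharper outer bounds and the corner points of the capacity region \cite{Nam,PW,GN}, as well as noisy-interference results for finite alphabets \cite{Qu}. We know of no result that enlarges the region (\ref{eq:classical}).

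The subject of this paper is the vector, or multiple-input multiple-output (MIMO), IC
\begin{equation}\label{eq:model}
y_1=H_1x_1+H_2x_2+z_1,\qquad y_2=H_3x_1+H_4x_2+z_2,
\end{equation}
where $x_i\in\mathbb C^{t_i}$, $z_i\sim\CN(0,\Id)$, and the complex matrices $H_1,\dots,H_4$ are arbitrary and known to all terminals. A code of length $n$ must satisfy
\begin{equation}\label{eq:constraint}
\frac1n\sum_{j=1}^n\E\big[x_i(j)x_i(j)^\dagger\big]\in\mathcal Q_i,\qquad i=1,2.
\end{equation}
Here $\mathcal Q_i$ is a set of positive semi-definite matrices such that $0\preceq Q'\preceq Q\in\mathcal Q_i$ implies $Q'\in\mathcal Q_i$. Covariance constraints $\{Q\preceq S_i\}$, power constraints $\{\tr Q\le P_i\}$ and per-antenna constraints are of this type.

Shang, Chen, Kramer and Poor \cite[Theorem 6]{SCKP} extended (\ref{eq:classical}) to MIMO ICs with covariance constraints. Their condition asks for a solution of coupled nonlinear matrix inequalities. Under power constraints, Annapureddy and Veeravalli \cite[Theorem 1]{AVmimo} showed that it is enough to check this condition at optimal covariance matrices of full rank, and Shang and Poor \cite[Theorem 2]{SP} added a condition that covers singular optimizers. All three results use a genie, and for scalar channels they give (\ref{eq:classical}).

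We prove a noisy-interference condition that contains these three and is strictly weaker. Under covariance constraints it is an eigenvalue test with no unknown matrices. For the scalar channel it is optimal in the low-power limit and within a factor $e$ of optimal at every power, in the sense of Theorem \ref{thm:scalar}. We do not determine the exact boundary of the noisy-interference region at positive powers.

The converse uses no genie. It reduces the problem to an inequality among four relative entropies. The genie conditions make this inequality hold even for Gaussian inputs with shifted means, and that requirement is what limits them. Means carry no information, so we remove them, and we then prove the inequality by interpolating between two channels. The tools are the relation between mutual information and minimum mean-square error (MMSE) \cite{GSV,PV} and a monotonicity property of MMSE matrices, closely related to those in \cite{BPPS,RPD}. The martingale behind this monotonicity is a form of F\"ollmer's drift \cite{Lehec}. Two earlier observations point in the same direction: centering strengthens Gaussian transport--entropy inequalities \cite{Fathi}, and the threshold (\ref{eq:classical}) reappears in a local Hermite analysis of the symmetric IC \cite{AZ}.

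Section II states the results, Section III gives examples, and Section IV contains the proofs. The following conventions are used.
\begin{itemize}
\item $\Id$ is the identity matrix. $X^\dagger$ and $|X|$ are the conjugate transpose and determinant of $X$, and $\|\cdot\|$ is the Euclidean or spectral norm.
\item $X\preceq Y$ means that $Y-X$ is positive semi-definite.
\item A square matrix $X$ of order $t_1+t_2$ has blocks $X_{11},X_{12},X_{21},X_{22}$, partitioned by user.
\item $x^n=(x(1),\dots,x(n))$, and logarithms are natural.
\item Signals are complex. The results and proofs also hold for real channels, with all rates halved.
\end{itemize}

\section{Main Results}

Given $S_1,S_2\succeq0$, put $S=\diag(S_1,S_2)$ and
\[
\Omega_1=\Id+H_2S_2H_2^\dagger,\qquad \Omega_2=\Id+H_3S_1H_3^\dagger.
\]
With inputs $x_i\sim\CN(0,S_i)$, TIN achieves the sum rate
\begin{equation}\label{eq:f}
f(S_1,S_2)=\log\big|\Id+H_1S_1H_1^\dagger\Omega_1^{-1}\big|+\log\big|\Id+H_4S_2H_4^\dagger\Omega_2^{-1}\big|.
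\end{equation}
Our conditions involve the matrices
\begin{align*}
U&=[H_1\ H_2]^\dagger\big(\Omega_1+H_1S_1H_1^\dagger\big)^{-1}[H_1\ H_2],& T_1&=H_3^\dagger\Omega_2^{-1}H_3,\\
V&=[H_3\ H_4]^\dagger\big(\Omega_2+H_4S_2H_4^\dagger\big)^{-1}[H_3\ H_4],& T_2&=H_2^\dagger\Omega_1^{-1}H_2,
\end{align*}
and
\[
L_1=U_{11}-T_1,\qquad L_2=V_{22}-T_2,\qquad \Lambda_1=L_1+V_{11},\qquad \Lambda_2=L_2+U_{22}.
\]
The matrix $\Lambda_i$ is the gradient of $f$ with respect to $S_i$. We also write $\bar T_1=\diag(T_1,0)$ and $\bar T_2=\diag(0,T_2)$.

\subsection{Sum-rate capacity of MIMO IC under covariance constraints}

\begin{theorem}\label{thm:cov}
Consider the MIMO IC (\ref{eq:model}) with $\mathcal Q_i=\{Q:0\preceq Q\preceq S_i\}$, and let
\[
\Theta_1=\begin{bmatrix}L_1&U_{12}\\U_{21}&\Lambda_2\end{bmatrix},\qquad
\Theta_2=\begin{bmatrix}\Lambda_1&V_{12}\\V_{21}&L_2\end{bmatrix}.
\]
If
\begin{equation}\label{eq:test}
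S^{1/2}\Theta_1S^{1/2}\succeq0\quad\text{and}\quad S^{1/2}\Theta_2S^{1/2}\succeq0,
\end{equation}
then the sum-rate capacity is $f(S_1,S_2)$.
\end{theorem}

No rank assumption is made on the channel matrices or on $S_1,S_2$. If both $S_i$ are nonsingular, (\ref{eq:test}) reads $\Theta_1\succeq0$ and $\Theta_2\succeq0$.

\subsection{Sum-rate capacity of MIMO IC under general constraints}

Under a power constraint, a code may use directions outside the range of $S_i$. The matrices $N_i$ in the next theorem account for these directions.

\begin{theorem}\label{thm:general}
Consider the MIMO IC (\ref{eq:model}) under (\ref{eq:constraint}). Suppose that $S_i\in\mathcal Q_i$ and $N_i\succeq0$ satisfy $N_iS_i=0$ and
\begin{equation}\label{eq:kkt}
\tr\big[(\Lambda_i+N_i)(Q-S_i)\big]\le0\quad\text{for all }Q\in\mathcal Q_i,\quad i=1,2.
\end{equation}
Suppose also that there are matrices $\Psi_1\succeq0$, with diagonal blocks $(N_1,\,L_2+N_2)$, and $\Psi_2\succeq0$, with diagonal blocks $(L_1+N_1,\,N_2)$, such that
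\begin{equation}\label{eq:lmi}
U+\Psi_1\succeq\bar T_1\quad\text{and}\quad V+\Psi_2\succeq\bar T_2.
\end{equation}
Then the sum-rate capacity is $f(S_1,S_2)$.
\end{theorem}

For power constraints, (\ref{eq:kkt}) follows from the Karush--Kuhn--Tucker conditions for maximizing $f$, namely $\Lambda_i+N_i=\mu_i\Id$ with $\mu_i\ge0$ and $\mu_i(P_i-\tr S_i)=0$. When $N_1=N_2=0$, the only candidates are $\Psi_1=\diag(0,L_2)$ and $\Psi_2=\diag(L_1,0)$, and the second hypothesis becomes $\Theta_1,\Theta_2\succeq0$.

We now compare with the genie-aided results. A Gaussian genie gives receiver $i$ the signal $E_ix_i+n_i$, where $n_i\sim\CN(0,\Sigma_i)$ and $\E[z_in_i^\dagger]=A_i$.

\begin{proposition}\label{prop:genie}
Let $\Sigma_i\succ0$ and $\Gamma_i=\Id-A_i\Sigma_i^{-1}A_i^\dagger\succ0$, and put
\begin{gather*}
B_1=E_1-A_1^\dagger\Omega_1^{-1}H_1,\qquad B_2=E_2-A_2^\dagger\Omega_2^{-1}H_4,\\
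O_i=B_i^\dagger\big(\Sigma_i-A_i^\dagger\Omega_i^{-1}A_i\big)^{-1}B_i.
\end{gather*}
Suppose that $B_1S_1=0$, $B_2S_2=0$, and
\begin{equation}\label{eq:useful}
E_1^\dagger\Sigma_1^{-1}E_1\succeq H_3^\dagger\Gamma_2^{-1}H_3,\qquad
E_2^\dagger\Sigma_2^{-1}E_2\succeq H_2^\dagger\Gamma_1^{-1}H_2.
\end{equation}
Then (\ref{eq:test}) holds, and matrices $\Psi_1,\Psi_2$ as in Theorem \ref{thm:general} exist whenever $N_i\succeq O_i$, $i=1,2$. There are channels that satisfy (\ref{eq:test}) and admit no such genie.
\end{proposition}

The hypotheses of \cite[Theorem 6]{SCKP} imply those of Proposition \ref{prop:genie} with $E_1=H_3$ and $E_2=H_2$, because they require $\Sigma_1\preceq\Gamma_2$ and $\Sigma_2\preceq\Gamma_1$. Hence Theorem \ref{thm:cov} contains that result. The same genie is used in \cite[Theorem 1]{AVmimo}, where $N_i=O_i=0$, and in \cite[Theorem 2]{SP}, whose additional condition is $N_i\succeq O_i$. Hence Theorem \ref{thm:general} contains both.

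\subsection{Sum-rate capacity of scalar IC under noisy interference}

For the channel (\ref{eq:scalar}) we have $\Omega_1=1+aP_2$ and $\Omega_2=1+bP_1$. Let
\[
\Pi=e^{f(P_1,P_2)}=\Big(1+\frac{P_1}{\Omega_1}\Big)\Big(1+\frac{P_2}{\Omega_2}\Big).
\]

\begin{theorem}\label{thm:scalar}
Consider the scalar IC (\ref{eq:scalar}) with $0<a,b\le1$.
\begin{enumerate}
\item The sum-rate capacity is $f(P_1,P_2)$ if
\begin{equation}\label{eq:new}
a(1+bP_1)+b(1+aP_2)^2\le1\quad\text{and}\quad a(1+bP_1)^2+b(1+aP_2)\le1.
\end{equation}
These inequalities are equivalent to $\partial\Pi/\partial P_i\ge1$ for $i=1,2$.
\item If the sum-rate capacity is $f(P_1,P_2)$, then
\begin{equation}\label{eq:necessary}
a(1+bP_1)+b(1+aP_2)\le1,
\end{equation}
and $\partial\Pi/\partial P_i>1/e$ for $i=1,2$.
\end{enumerate}
\end{theorem}

Condition (\ref{eq:new}) holds whenever the \emph{squares} of the two terms in (\ref{eq:classical}) sum to at most one. For $a=b$ and $P_1=P_2=P$, the theorem says that the channel has noisy interference
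\begin{align*}
\text{if}\quad&(1+aP)^3\le1+P+aP,\\
\text{and only if}\quad&(1+aP)^3<e\,(1+P+aP).
\end{align*}
The left sides of (\ref{eq:new}) and (\ref{eq:necessary}) exceed $a+b$ and tend to $a+b$ as the powers tend to zero. This gives an exact statement about the cross gains.

\begin{corollary}\label{cor:low}
Let $0<a,b\le1$. If $a+b<1$, the sum-rate capacity of (\ref{eq:scalar}) is $f(P_1,P_2)$ for all sufficiently small powers. If $a+b\ge1$, it is strictly larger than $f(P_1,P_2)$ for all $P_1,P_2>0$.
\end{corollary}

Part 2 of Theorem \ref{thm:scalar} comes from the standard comparison with time sharing and power control, as in \cite{Costa,BHBE}. That comparison requires the tangent plane of $f$ at $(P_1,P_2)$ to lie above the graph of $f$. Whether this requirement is also sufficient remains open.

\subsection{Sum-rate capacity of scalar IC under moderate interference}

A different interpolation yields exact sum-rate capacities outside the noisy-interference region.

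\begin{theorem}\label{thm:tdm}
Consider the scalar IC (\ref{eq:scalar}) with $0<a,b<1$. Let $p=P_1+P_2$ and
\[
\psi(s)=\log(1+ps)-\frac{ps}{1+ps}.
\]
If $\psi(a)+\psi(b)=\psi(1)$, then the sum-rate capacity is $\log(1+p)$, and time division achieves it.
\end{theorem}

The function $\psi$ increases strictly from $\psi(0)=0$. So for every $p$ and every $a\in(0,1)$, exactly one $b\in(0,1)$ satisfies the hypothesis. As $p\to0$, the curve of such pairs tends to $a^2+b^2=1$.

\section{Numerical Results}

\begin{example}
Let $a=b$ and $P_1=P_2=P$ in (\ref{eq:scalar}). The table lists, after rounding, the largest $a$ allowed by the earlier condition (\ref{eq:classical}), by the new condition (\ref{eq:new}), and by the necessary condition (\ref{eq:sharp}) of Section IV.
\begin{center}
\begin{tabular}{c|ccc}
$P$&earlier&new&upper limit\\\hline
$\to0$&0.250&0.500&0.500\\
0.1&0.238&0.467&0.477\\
1&0.180&0.325&0.362\\
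10&0.0785&0.131&0.163\\
100&0.0230&0.0371&0.0494
\end{tabular}
\end{center}
For $P=1$, Theorem \ref{thm:tdm} also gives the sum-rate capacity $\log3$ at $a\approx0.546$.
\end{example}

\begin{example}
Let $H_1=H_4=\Id$ and $S_i=P_i\Id$. Let $H_2,H_3$ be any matrices with $\|H_2\|^2\le a$ and $\|H_3\|^2\le b$, where $a,b>0$ satisfy (\ref{eq:new}). Mark the quantities of the scalar channel (\ref{eq:scalar}) by a superscript $s$. Then $T_1\preceq T_1^s\Id$ and $L_2\succeq L_2^s\Id\succeq0$, so for $v=(v_1,v_2)$,
\[
v^\dagger\Theta_1v\ge\frac{\|v_1+H_2v_2\|^2}{1+P_1+aP_2}-T_1^s\|v_1\|^2+L_2^s\|v_2\|^2.
\]
The right side is at least the quadratic form of $\Theta_1^s$ at $\big(\|v_1\|,-\min\{\|v_2\|,\|v_1\|/\sqrt a\}\big)$, which is nonnegative. The same holds for $\Theta_2$. All these MIMO ICs therefore have noisy interference, however their cross links are aligned.
\end{example}

\begin{example}
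Let each transmitter have one antenna and power $P$. Take $H_1=H_4=d$ and $H_2=H_3=\sqrt a\,c$, where $c,d$ are real unit vectors at an angle of $45^\circ$. The condition of \cite{AVmimo} for this channel is $a\le1/2$. For $P=1$ and $a=0.55$ we obtain
\[
L_1\approx0.0965,\qquad \Lambda_2\approx0.3885,\qquad |U_{12}|^2\approx0.0345<L_1\Lambda_2.
\]
By symmetry, Theorem \ref{thm:cov} applies. It also applies to every $a<2/3$ once $P$ is small enough.
\end{example}

\section{Proofs of the Main Results}

\subsection{Preliminaries}

Fix $n$ and $S=\diag(S_1,S_2)\succeq0$. Let $x_1^n$ and $x_2^n$ be independent sequences with zero mean and finite second moments. Let $x(j)$ stack $x_1(j)$ and $x_2(j)$, and write
\[
Q=\frac1n\sum_{j=1}^n\E\big[x(j)x(j)^\dagger\big]=\diag(Q_1,Q_2).
\]
A matrix $H$ with $t_1+t_2$ columns defines a \emph{test channel} $y(j)=Hx(j)+z(j)$, where the $z(j)$ are independent $\CN(0,\Id)$ vectors, independent of the inputs. We attach to it the matrices
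\begin{equation}\label{eq:W}
M=H^\dagger H,\qquad W=H^\dagger(\Id+HSH^\dagger)^{-1}H=M(\Id+SM)^{-1}.
\end{equation}

\begin{lemma}\label{lem:W}
The map $M\mapsto W$ is a bijection from the positive semi-definite cone onto the convex set $\mathcal W=\{W\succeq0:S^{1/2}WS^{1/2}\prec\Id\}$. The map and its inverse preserve the order $\preceq$, and along differentiable paths
\begin{equation}\label{eq:dM}
\dot M=(\Id+MS)\,\dot W\,(\Id+SM).
\end{equation}
Moreover, $\beta(W)=M_{22}(\Id+S_2M_{22})^{-1}$ is convex on $\mathcal W$ with respect to $\preceq$.
\end{lemma}
The proof is in Appendix A.

For a test channel, define
\begin{gather*}
\MI=\frac1nI(x^n;y^n),\qquad K=\frac1n\sum_{j=1}^n\E\big[\Cov(x(j)\mid y^n)\big],\\
g(j)=\E\big[x(j)-SH^\dagger z(j)\mid y^n\big],\qquad G=\frac1n\sum_{j=1}^n\E\big[g(j)g(j)^\dagger\big],
\end{gather*}
and
\begin{equation}\label{eq:D}
D=\log|\Id+SM|+\tr[W(Q-S)]-\MI.
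\end{equation}
The quantity $nD$ is the relative entropy of $y^n$ from the output produced by independent $\CN(0,S)$ inputs.

The vectors $H^\dagger y(j)$ form a sufficient statistic, and given the inputs they have the laws $\CN(Mx(j),M)$. So $\MI$, $K$ and $D$ depend on $H$ only through $M$, or equivalently through $W$. Identity (\ref{eq:G}) in Appendix B shows that the same is true of $G$. We regard all four as functions on $\mathcal W$.

\begin{lemma}[{\cite[Theorem 1]{PV}}]\label{lem:PV}
Let $x$ have any distribution with finite second moments, and let $z\sim\CN(0,\Id)$ be independent of $x$. Then $I(x;Hx+z)$ is differentiable in $H$, and its complex gradient is $H\,\E[\Cov(x\mid Hx+z)]$.
\end{lemma}

Applying Lemma \ref{lem:PV} to a block of $n$ letters gives, along any differentiable path of matrices $H$,
\begin{equation}\label{eq:immse}
\dot\MI=\tr(K\dot M).
\end{equation}

\begin{lemma}\label{lem:G}
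The function $G$ has the following properties on $\mathcal W$.
\begin{enumerate}
\item If $W_\lambda=\lambda W_1+(1-\lambda)W_0$, then
\[
D(W_1)-D(W_0)=\int_0^1\tr\big[G(W_\lambda)(W_1-W_0)\big]\,d\lambda.
\]
\item If $W\preceq W'$, then $G(W)\preceq G(W')$.
\item There are functions $J_1,J_2$, nondecreasing with respect to $\preceq$, such that
\[
G(\diag(T,0))=\diag(J_1(T),0),\qquad G(\diag(0,T))=\diag(0,J_2(T)).
\]
\item If $\Psi\succeq0$ and $\Psi_{11}S_1=0$, then
\[
\tr[G(W)\Psi]\le\tr(Q_1\Psi_{11})+\tr\big[J_2(\beta(W))\Psi_{22}\big].
\]
\end{enumerate}
\end{lemma}
The proof is in Appendix B. Parts 3 and 4 use that the inputs are independent and have zero mean.

\begin{lemma}\label{lem:neg}
If $t_1=t_2=1$ and $H=[\sqrt u\ \sqrt v]$ with $u,v>0$, then $\re K_{12}\le0$.
\end{lemma}
This is a consequence of the concavity of $\MI$ in $M$ \cite{RPD}. A direct proof is in Appendix C.

\subsection{Proof of Theorem \ref{thm:general}}

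Gaussian codebooks and TIN achieve $f(S_1,S_2)$, so only the converse is needed. Take a sequence of codes that achieves $(R_1,R_2)$, and subtract the mean from each input. This changes no mutual information, and the resulting matrices $Q_i$ still belong to $\mathcal Q_i$.

The test channels $[H_1\ H_2]$, $[0\ H_2]$, $[H_3\ H_4]$ and $[H_3\ 0]$ have $W=U$, $\bar T_2$, $V$ and $\bar T_1$, respectively. By Fano's inequality, with $\epsilon\to0$ as $n\to\infty$,
\begin{align}
R_1+R_2-\epsilon&\le\frac1nI(x_1^n;y_1^n)+\frac1nI(x_2^n;y_2^n)\nonumber\\
&\overset{(a)}=\MI(U)-\MI(\bar T_2)+\MI(V)-\MI(\bar T_1)\label{eq:fano}\\
&\overset{(b)}=f(S_1,S_2)+\sum_{i=1}^2\tr[\Lambda_i(Q_i-S_i)]-\Delta,\label{eq:expand}
\end{align}
where
\[
\Delta=D(U)-D(\bar T_1)+D(V)-D(\bar T_2).
\]
Step (a) uses the chain rule and the independence of the inputs. Step (b) uses (\ref{eq:D}) and the fact that $Q-S$ is block diagonal.

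To bound $\Delta$, we join the channel seen by receiver 1 to the interfering link of transmitter 1 by the segment
\[
W_\lambda=\lambda U+(1-\lambda)\bar T_1,\qquad0\le\lambda\le1.
\]
Since $\beta(\bar T_1)=0$ and $\beta(U)=T_2$, the convexity of $\beta$ gives the second of the inequalities
\begin{equation}\label{eq:levels}
W_\lambda\succeq(1-\lambda)\bar T_1,\qquad\beta(W_\lambda)\preceq\lambda T_2.
\end{equation}
The first holds because $U\succeq0$.

By (\ref{eq:lmi}), the matrix $C=U-\bar T_1+\Psi_1$ is positive semi-definite, and $C_{11}=L_1+N_1$. Parts 2 and 3 of Lemma \ref{lem:G} and the first inequality in (\ref{eq:levels}) give
\[
\tr[G(W_\lambda)C]\ge\tr\big[J_1((1-\lambda)T_1)(L_1+N_1)\big].
\]
Parts 3 and 4 and the second inequality in (\ref{eq:levels}) give
\[
\tr[G(W_\lambda)\Psi_1]\le\tr(Q_1N_1)+\tr\big[J_2(\lambda T_2)(L_2+N_2)\big].
\]
Subtract these bounds and integrate over $\lambda$. With $\bar J_i=\int_0^1J_i(\lambda T_i)\,d\lambda$, part 1 of Lemma \ref{lem:G} yields
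\begin{equation}\label{eq:half1}
D(U)-D(\bar T_1)\ge\tr[\bar J_1(L_1+N_1)]-\tr[\bar J_2(L_2+N_2)]-\tr(Q_1N_1).
\end{equation}
Exchanging the roles of the two users yields
\begin{equation}\label{eq:half2}
D(V)-D(\bar T_2)\ge\tr[\bar J_2(L_2+N_2)]-\tr[\bar J_1(L_1+N_1)]-\tr(Q_2N_2).
\end{equation}
When (\ref{eq:half1}) and (\ref{eq:half2}) are added, the terms in $\bar J_1$ and $\bar J_2$ cancel. Thus $\Delta\ge-\sum_i\tr(Q_iN_i)$. Since $N_iS_i=0$, (\ref{eq:expand}) and (\ref{eq:kkt}) give
\[
R_1+R_2-\epsilon\le f(S_1,S_2)+\sum_{i=1}^2\tr\big[(\Lambda_i+N_i)(Q_i-S_i)\big]\le f(S_1,S_2).
\]

\subsection{Proof of Theorem \ref{thm:cov}}

Every admissible input of user $i$ lies almost surely in the range of $S_i$. Hence the channel is equivalent to the one with matrices $H_1S_1^{1/2}$, $H_2S_2^{1/2}$, $H_3S_1^{1/2}$, $H_4S_2^{1/2}$ and identity covariance constraints. This change preserves $f$ and replaces $\Theta_i$ by $S^{1/2}\Theta_iS^{1/2}$. We may therefore assume that $S=\Id$ and $\Theta_1,\Theta_2\succeq0$.

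The diagonal blocks $L_i$ and $\Lambda_i$ are then positive semi-definite, so (\ref{eq:kkt}) holds with $N_i=0$. Take $\Psi_1=\diag(0,L_2)$ and $\Psi_2=\diag(L_1,0)$. Then $U+\Psi_1-\bar T_1=\Theta_1$ and $V+\Psi_2-\bar T_2=\Theta_2$, and Theorem \ref{thm:general} applies.

\subsection{Proof of Proposition \ref{prop:genie}}

For a nondegenerate Gaussian vector $w$, let $\chi(w)=\E[w]^\dagger\Cov(w)^{-1}\E[w]$. This quantity is invariant under invertible linear maps, is additive over independent subvectors, and does not increase when components are deleted.

Fix $v=(v_1,v_2)$ and take independent inputs $x_i\sim\CN(v_i,S_i)$. Put $s_1=E_1x_1+n_1$, $w=H_2x_2+z_1$, and
\[
\eta=s_1-A_1^\dagger\Omega_1^{-1}y_1=B_1x_1+n_1-A_1^\dagger\Omega_1^{-1}w.
\]
Since $B_1S_1=0$, the term $B_1x_1$ is constant. Thus $\eta$ is uncorrelated with $x_1$ and $w$, and so is independent of $y_1$. Its covariance $\Sigma_1-A_1^\dagger\Omega_1^{-1}A_1$ is positive definite because $\Gamma_1\succ0$ and $\Omega_1\succeq\Id$. It follows that
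\[
\chi(y_1)+\chi(\eta)=\chi(y_1,s_1)\ge\chi(s_1).
\]
Define $\Psi\succeq0$ by $v^\dagger\Psi v=\chi(\eta)$, and let $T_i'=E_i^\dagger(\Sigma_i+E_iS_iE_i^\dagger)^{-1}E_i$. The last inequality reads
\begin{equation}\label{eq:g1}
U+\Psi\succeq\diag(T_1',0).
\end{equation}

Setting $v_2=0$ shows that $\Psi_{11}=O_1$. For $v_1=0$ we have
\[
\chi(\eta)=\chi(w,n_1)-\chi(w)=\chi(w-A_1\Sigma_1^{-1}n_1)-\chi(w).
\]
Therefore, by (\ref{eq:useful}) and the order preservation in Lemma \ref{lem:W},
\begin{equation}\label{eq:g2}
0\preceq\Psi_{22}=H_2^\dagger\big(\Gamma_1+H_2S_2H_2^\dagger\big)^{-1}H_2-T_2\preceq T_2'-T_2.
\end{equation}
The counterpart of (\ref{eq:g2}) at receiver 2 gives $T_1'\succeq T_1$. The lower diagonal block of the counterpart of (\ref{eq:g1}) gives $V_{22}+O_2\succeq T_2'$. Hence
\[
U+\Psi\succeq\bar T_1,\qquad\Psi_{11}=O_1,\qquad\Psi_{22}\preceq L_2+O_2.
\]
If $N_i\succeq O_i$, adding a block-diagonal positive semi-definite matrix to $\Psi$ produces $\Psi_1$. The matrix $\Psi_2$ is obtained in the same way.

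Now take $N_i=O_i$, so that $N_iS_i=0$. The positive semi-definite matrix $S^{1/2}\Psi_1S^{1/2}$ has a zero upper diagonal block, and hence equals $S^{1/2}\diag(0,L_2)S^{1/2}$. Multiplying $U+\Psi_1-\bar T_1\succeq0$ on both sides by $S^{1/2}$ gives the first half of (\ref{eq:test}). The second half is symmetric.

For the last claim, let $S\succ0$. Then $O_i=0$ and $\Psi\preceq\diag(0,T_2'-T_2)$. Adding (\ref{eq:g1}) to its counterpart gives
\[
U+V\succeq\bar T_1+\bar T_2.
\]
For the symmetric scalar channel, the quadratic forms at $v=(1,-1)$ give $(1-\sqrt a)^2(1+aP)\ge a(1+P+aP)$, that is, $2\sqrt a\,(1+aP)\le1$. This fails for $a=0.3$ and $P=1$. These values satisfy (\ref{eq:new}), which implies (\ref{eq:test}) as shown next.

\subsection{Proof of Theorem \ref{thm:scalar} and Corollary \ref{cor:low}}

For the scalar channel,
\[
L_1=\frac{1-b\Omega_1}{(\Omega_1+P_1)\Omega_2},\qquad L_2=\frac{1-a\Omega_2}{(\Omega_2+P_2)\Omega_1},
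\]
and
\[
|\Theta_1|=L_1L_2-\frac{ab}{(\Omega_1+P_1)\Omega_2}
=\frac{1-a\Omega_2-b\Omega_1^2}{\Omega_1\Omega_2(\Omega_1+P_1)(\Omega_2+P_2)}.
\]
Exchanging the users gives $|\Theta_2|$. Under (\ref{eq:new}), both determinants and all diagonal entries are nonnegative, so Theorem \ref{thm:cov} applies. The equivalent form of (\ref{eq:new}) follows from
\[
\frac{\partial\Pi}{\partial P_2}=1+\frac{P_1\big(1-a\Omega_2-b\Omega_1^2\big)}{\Omega_1^2\Omega_2}
\]
and the corresponding identity for $P_1$. This proves part 1.

Now suppose that the sum-rate capacity is $f(P_1,P_2)$, and fix $q_1,q_2\ge0$. Use TIN with powers $q_i$ for a small fraction $\tau$ of the time, and with powers $(P_i-\tau q_i)/(1-\tau)$ for the rest. The resulting sum rate cannot exceed $f(P_1,P_2)$. Differentiating at $\tau=0$ gives
\begin{equation}\label{eq:tangent}
f(q_1,q_2)\le f(P_1,P_2)+\Lambda_1(q_1-P_1)+\Lambda_2(q_2-P_2).
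\end{equation}
In particular, the second derivative of $f$ at $(P_1,P_2)$ in the direction $(1,-1)$ is at most zero. This derivative is
\[
\left[\frac{b^2}{\Omega_2^2}-\frac{(1-a)^2}{(\Omega_1+P_1)^2}\right]+\left[\frac{a^2}{\Omega_1^2}-\frac{(1-b)^2}{(\Omega_2+P_2)^2}\right].
\]
Since $a,b\le1$ and
\[
b(\Omega_1+P_1)-(1-a)\Omega_2=a(\Omega_2+P_2)-(1-b)\Omega_1=a\Omega_2+b\Omega_1-1,
\]
both brackets have the sign of $a\Omega_2+b\Omega_1-1$. This proves (\ref{eq:necessary}).

Taking $q_1=0$ and $q_2\to\infty$ in (\ref{eq:tangent}) shows that $\Lambda_2>0$, and likewise $\Lambda_1>0$. Also $\Lambda_2\le V_{22}<1$, because $U_{22}\le T_2$. We may therefore take $q_1=0$ and $q_2=1/\Lambda_2-1$. Since $\partial\Pi/\partial P_2=\Lambda_2\Pi$, this gives
\begin{equation}\label{eq:sharp}
\log\frac{\partial\Pi}{\partial P_2}\ge-1+\Lambda_2+\Lambda_1P_1+\Lambda_2P_2.
\end{equation}
The right side exceeds $-1$. The same argument applies to $P_1$, which proves part 2.

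Corollary \ref{cor:low} follows because (\ref{eq:new}) holds for small powers when $a+b<1$, while (\ref{eq:necessary}) fails for all positive powers when $a+b\ge1$.

\subsection{Proof of Theorem \ref{thm:tdm}}

Let user $i$ transmit alone with power $p$ for a fraction $P_i/p$ of the time. This achieves the sum rate $\log(1+p)$.

For the converse, center the inputs as before, and let $\phi(u,v)$ be the value of $\MI$ for $H=[\sqrt u\ \sqrt v]$. By (\ref{eq:fano}),
\begin{equation}\label{eq:tdmfano}
R_1+R_2-\epsilon\le[\phi(1,a)-\phi(b,0)]+[\phi(b,1)-\phi(0,a)].
\end{equation}
For $0\le v\le a$, define $u=u(v)$ by $\psi(u)=\psi(b)+\psi(v)$. Then $u(0)=b$ and $u(a)=1$. Since $\psi'(s)=p^2s/(1+ps)^2$, the relation $\psi'(u)u'=\psi'(v)$ allows us to set
\[
\ell=\frac{p\sqrt{uu'}}{1+pu}=\frac{p\sqrt v}{1+pv},\qquad\ell^2=\psi'(v).
\]
For $0<v<a$,
\begin{align*}
\frac{d}{dv}\phi(u(v),v)&=u'K_{11}+K_{22}+\frac{u'v+u}{\sqrt{uv}}\re K_{12}\\
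&\overset{(a)}\le u'K_{11}+K_{22}+2\sqrt{u'}\re K_{12}\\
&\overset{(b)}\le\big(\sqrt{u'}-\ell\sqrt u\big)^2Q_1+\big(1-\ell\sqrt v\big)^2Q_2+\ell^2\\
&=\frac{u'Q_1}{(1+pu)^2}+\frac{Q_2}{(1+pv)^2}+\psi'(v).
\end{align*}
The first line is (\ref{eq:immse}). Step (a) uses Lemma \ref{lem:neg} and $u'v+u\ge2\sqrt{u'uv}$. The second line is the average MMSE in estimating $\sqrt{u'}x_1(j)+x_2(j)$ from $y^n$, and step (b) bounds it by the error of the estimate $\ell y(j)$. Integration gives
\[
\phi(1,a)-\phi(b,0)\le Q_1\Big(\frac1{1+p}-\frac b{1+pb}\Big)+\frac{aQ_2}{1+pa}+\psi(a).
\]
Add the corresponding bound with the users exchanged, and substitute in (\ref{eq:tdmfano}). Since $Q_1+Q_2\le p$,
\[
R_1+R_2-\epsilon\le\frac{Q_1+Q_2}{1+p}+\psi(1)\le\log(1+p).
\]

\section*{Appendix}
\setcounter{subsection}{0}

\subsection{Proof of Lemma \ref{lem:W}}

With $X=S^{1/2}MS^{1/2}$ we have $S^{1/2}WS^{1/2}=X(\Id+X)^{-1}\prec\Id$, so $W\in\mathcal W$. From $\Id-SW=(\Id+SM)^{-1}$ we get $M=W(\Id-SW)^{-1}$, so the map is injective. Conversely, if $W=Z^\dagger Z\in\mathcal W$, then $ZSZ^\dagger\prec\Id$, and
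\begin{equation}\label{eq:HZ}
H=(\Id-ZSZ^\dagger)^{-1/2}Z
\end{equation}
satisfies (\ref{eq:W}). So the map is surjective.

Differentiating $M=W(\Id-SW)^{-1}$ gives (\ref{eq:dM}). By (\ref{eq:dM}), $\dot M\succeq0$ if and only if $\dot W\succeq0$. Integrating along segments shows that both maps preserve the order.

Let $S_0=\diag(S_1,0)$. Then
\[
M\big(\Id+(S-S_0)M\big)^{-1}=W(\Id-S_0W)^{-1}
=W+WS_0^{1/2}\big(\Id-S_0^{1/2}WS_0^{1/2}\big)^{-1}S_0^{1/2}W.
\]
The matrix $\Id+(S-S_0)M$ is block lower triangular, so the lower diagonal block of the left side is $\beta(W)$. On the right side, $\Id-S_0^{1/2}WS_0^{1/2}\succ0$ for $W\in\mathcal W$. The map $(X,Y)\mapsto X^\dagger Y^{-1}X$ is jointly convex for $Y\succ0$, since
\[
v^\dagger X^\dagger Y^{-1}Xv=\max_w\big\{2\re(w^\dagger Xv)-w^\dagger Yw\big\}.
\]
Hence the right side is convex in $W$, and so is $\beta$.

\subsection{Proof of Lemma \ref{lem:G}}

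Put
\[
\xi(j)=x(j)-SH^\dagger z(j)=(\Id+SM)x(j)-SH^\dagger y(j).
\]
Then $g(j)=\E[\xi(j)\mid y^n]$, and
\[
\xi(j)-g(j)=(\Id+SM)\big(x(j)-\E[x(j)\mid y^n]\big).
\]
This difference is orthogonal to $g(j)$. The average second moment of $\xi(j)$ is $Q+SMS$, and therefore
\begin{equation}\label{eq:G}
G=Q+SMS-(\Id+SM)K(\Id+MS).
\end{equation}

\emph{Part 1.} Let $Z_\lambda$ stack $\sqrt\lambda\,W_1^{1/2}$ and $\sqrt{1-\lambda}\,W_0^{1/2}$, so that $Z_\lambda^\dagger Z_\lambda=W_\lambda$. Formula (\ref{eq:HZ}) then gives a path of test channels that is continuous on $[0,1]$ and smooth on $(0,1)$. By (\ref{eq:D}), (\ref{eq:immse}) and (\ref{eq:dM}),
\begin{align*}
\dot D&=\tr\big[(\Id+SM)^{-1}S\dot M\big]+\tr\big[(Q-S)\dot W\big]-\tr(K\dot M)\\
&=\tr\Big[\big(S+SMS+Q-S-(\Id+SM)K(\Id+MS)\big)\dot W\Big]=\tr(G\dot W).
\end{align*}
This derivative is bounded, because $0\preceq G\preceq Q+SMS$. Integrating it proves the claim.

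\emph{Part 2.} By Lemma \ref{lem:W}, the matrix $M'$ that corresponds to $W'$ equals $M+F^\dagger F$ for some $F$. Realize it by appending to $y(j)$ the observation $Fx(j)+z'(j)$, with new independent noise $z'(j)$. For the enlarged channel, $\xi'(j)=\xi(j)-SF^\dagger z'(j)$. Hence
\[
\E[g'(j)\mid y^n]=\E[\xi'(j)\mid y^n]=g(j),
\]
and $G(W)\preceq G(W')$ by Jensen's inequality.

\emph{Part 3.} The matrix $\diag(T,0)$ is realized by a test channel of the form $[F_1\ 0]$. The second block of $\xi(j)$ is then $x_2(j)$, which has zero mean and is independent of $y^n$. So the second block of $g(j)$ vanishes, and $G$ has the stated form. The case of $\diag(0,T)$ is symmetric. The functions $J_i$ are nondecreasing by part 2.

\emph{Part 4.} Write $H=[F_1\ F_2]$ and $\Psi=X^\dagger X$ with $X=[X_1\ X_2]$. The hypothesis $\Psi_{11}S_1=0$ gives $X_1S_1=0$. Thus
\[
X\xi(j)=X_1x_1(j)+X_2\xi_2(j),\qquad\xi_2(j)=x_2(j)-S_2F_2^\dagger z(j).
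\]
Let $\tilde y(j)=F_2x_2(j)+z(j)$ and $\tilde g(j)=\E[\xi_2(j)\mid\tilde y^n]$. The test channel $[0\ F_2]$ corresponds to the matrix $\diag(0,\beta(W))$, so the average second moment of $\tilde g(j)$ is $J_2(\beta(W))$. Since $x_1^n$ is independent of $(x_2^n,z^n)$,
\[
\E[X\xi(j)\mid x_1^n,y^n]=X_1x_1(j)+X_2\tilde g(j).
\]
The two terms on the right are independent and have zero mean. Jensen's inequality now gives
\[
\E\|Xg(j)\|^2\le\E\|X_1x_1(j)\|^2+\E\|X_2\tilde g(j)\|^2.
\]
Averaging over $j$ proves the claim.

\subsection{Proof of Lemma \ref{lem:neg}}

Fix $y^n$, and let $c=\sqrt{uv}$. The conditional law of $(x_1^n,x_2^n)$ is a product measure weighted by $\exp(-2c\re\langle x_1^n,x_2^n\rangle)$. Draw two independent pairs $(\alpha,\gamma)$ and $(\alpha',\gamma')$ from this law, and put $\delta=\re\langle\alpha-\alpha',\gamma-\gamma'\rangle$. Since
\[
2\re\big(\langle\alpha,\gamma\rangle+\langle\alpha',\gamma'\rangle\big)=\re\langle\alpha+\alpha',\gamma+\gamma'\rangle+\delta,
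\]
the joint law of the two pairs is $e^{-c\delta}\nu$, where the measure $\nu$ is invariant under the exchange of $\gamma$ and $\gamma'$. This exchange reverses the sign of $\delta$. Consequently,
\[
\E[\delta\mid y^n]=\int\delta e^{-c\delta}\,d\nu=-\int\delta\sinh(c\delta)\,d\nu\le0.
\]
Averaging over $y^n$ gives $2n\re K_{12}=\E[\delta]\le0$.

\end{document}
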